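\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dvg}{div}

\title[Two-point comparison principle]{Two-point comparison principle and Lipschitz regularity of parabolic minimizers in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a comparison principle which relates the values of a parabolic subminimizer and a superminimizer at two different points of a metric measure space with a lower Ricci curvature bound in the sense of Lott, Sturm and Villani. It implies that in every $\CD(K,\infty)$ space the nonlinear heat flow takes bounded data to Lipschitz functions, with the sharp constant. We also obtain the sharp decay of Lipschitz constants, Wang's Harnack inequality, the Gaussian isoperimetric inequality for $K>0$ and, under the entropic condition $\CD^e(0,N)$, the Li--Yau Harnack inequality. The space is not assumed to be infinitesimally Hilbertian, non-branching or locally compact.
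\end{abstract}

\subjclass[2020]{30L99, 35K92, 53C23, 35B51}
\maketitle

\section{Introduction}

This paper concerns the regularity of parabolic minimizers in metric measure spaces. The Euclidean model is
\[
\frac{\partial u}{\partial t}-\dvg(|Du|^{p-2}Du)=0,\qquad 1<p<\infty,
\]
whose solutions are characterized by the inequality
\[
p\int\frac{\partial u}{\partial t}\,\eta\,dx+\int|Du|^p\,dx\le\int|Du-D\eta|^p\,dx
\]
for all test functions $\eta$. With the minimal upper gradient in place of $|Du|$, this inequality is meaningful in a metric measure space. We write $H_tf$ for the solution with initial value $f$. For $p=2$ this is the heat flow of the space, and in general it is nonlinear.

Under a doubling condition and a Poincar\'e inequality, Kinnunen and Masson \cite{KM} proved a comparison principle for parabolic sub- and superminimizers. H\"older continuity and Harnack estimates in that setting are studied in \cite{KMMP,MS}, and Elenius and Kinnunen \cite{EK} have shown that the two assumptions are equivalent to a Harnack inequality for a doubly nonlinear equation. They do not give Lipschitz continuity, see \cite{KRS}. The natural additional hypothesis is the curvature-dimension condition $\CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{St}, which for $N<\infty$ implies local doubling and a local Poincar\'e inequality \cite{St,R}.

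Gradient estimates under this condition are known in two situations. The first is that of $\RCD$ spaces, where the heat flow is assumed to be linear. There, Lipschitz regularity is due to Ambrosio, Gigli and Savar\'e \cite{AGS3}, and the Harnack and isoperimetric inequalities below are found in \cite{GM,J,Li,AM}. The second is that of smooth Finsler manifolds, where Ohta and Sturm \cite{OS2} and Ohta \cite{O} use a Bochner formula. Neither approach applies to a general $\CD(K,\infty)$ space. The Bochner formula needs a smooth structure. The linear theory rests on the contraction of the heat flow in the Wasserstein distance, which fails already in non-Euclidean normed spaces \cite{OS1}. Localization gives sharp isoperimetric inequalities without linearity, but it requires $N<\infty$ and an essentially non-branching space \cite{CM}.

We show that the estimates follow from the curvature condition alone. Our main result, Theorem \ref{thm:main}, is a comparison principle for inequalities of the form
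\[
V(x,t)-U(y,t)\le c(t,d(x,y)),
\]
where $V$ is a subsolution and $U$ is a supersolution. For $p=2$ it implies that in every $\CD(K,\infty)$ space
\[
\Lip(H_tf)\le e^{-Kt}\Lip(f)
\quad\text{and}\quad
\Lip(H_tf)\le\Big(\frac{K}{2\pi(e^{2Kt}-1)}\Big)^{1/2}(\sup f-\inf f).
\]
It also yields Wang's Harnack inequality \cite{W}, the isoperimetric inequality of Bakry and Ledoux \cite{BL}, and, under a dimension bound, the Harnack inequality of Li and Yau \cite{LY}. All of them hold with the Riemannian constants, see Theorems \ref{thm:lip}, \ref{thm:iso} and \ref{thm:LY}. To our knowledge these results are new in this generality. Theorem \ref{thm:p} treats all $1<p<\infty$. Our regularity results concern the Cauchy problem in the whole space, and we do not prove interior Lipschitz estimates for arbitrary local minimizers.

Two-point maximum principles are classical in the smooth setting, see \cite{IL,AC}, and Bakry, Gentil and Ledoux \cite{BGL} related Harnack inequalities to inf-convolutions for linear diffusions. We replace the pair of points where a maximum is attained by a transport plan which solves a penalized problem, of the type studied in \cite{LMS}. Related penalizations are used for Hamilton--Jacobi equations in spaces of measures, see \cite{DS}. The marginals of our plan are admissible test functions, and they take the place of the function $(v-u)_+$ in \cite{KM}. We then differentiate the entropy along a Wasserstein geodesic, as in \cite{AGS3}. The new point is that the two resulting inequalities can be combined using only the convexity of $g\mapsto g^p$.

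\section{Preliminaries}

\subsection{General assumptions}
Throughout, $(X,d)$ is a complete separable metric space and $\mu$ is a Borel measure which is positive and finite on balls. We fix $1<p<\infty$ and $q=p/(p-1)$. For an open set $\Omega$, the notation $Y\Subset\Omega$ means that $Y\subset\Omega$ is closed, bounded and at a positive distance from $X\setminus\Omega$. We write $\Omega_T=\Omega\times(0,T)$.

\subsection{Upper gradients}
A Borel function $g\ge0$ is an upper gradient of $u$ if $|u(x)-u(y)|\le\int_\gamma g\,ds$ for all rectifiable paths $\gamma$ joining $x$ to $y$. We denote the minimal $p$-weak upper gradient by $g_u$, and refer to \cite{BB} for its properties. It is local: $g_u=g_v$ almost everywhere in $\{u=v\}$. If $u,v$ are bounded and $\Theta$ is of class $C^1$, then absolute continuity on $p$-almost every path gives
\begin{equation}\label{chain}
g_{\Theta(u,v)}\le|\partial_1\Theta(u,v)|\,g_u+|\partial_2\Theta(u,v)|\,g_v .
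\end{equation}
For a Lipschitz function $f$ we set
\[
\lip f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},\qquad
\lip^+f(x)=\limsup_{y\to x}\frac{(f(y)-f(x))_+}{d(x,y)}.
\]
If $\gamma$ has unit speed, then $|(f\circ\gamma)'|\le(\lip^+f)\circ\gamma$ wherever the derivative exists. Hence $g_f\le\lip^+f$ almost everywhere.

\subsection{Newtonian spaces}
The space $N^{1,p}(X)$ consists of the functions in $L^p(X)$ with an upper gradient in $L^p(X)$. We write $u\in N^{1,p}_{\loc}(\Omega)$ if $\chi u\in N^{1,p}(X)$ for every Lipschitz function $\chi$ supported in some $Y\Subset\Omega$. The next lemma is the density in energy of Lipschitz functions \cite{AGS1,EB}, followed by a truncation and multiplication by a cutoff function.

\begin{lemma}\label{lem:density}
Let $f\in N^{1,p}(X)$ have bounded support and let $0\le f\le C$. There are Lipschitz functions $0\le f_n\le C$, supported in a fixed bounded set, such that $f_n\to f$ almost everywhere and $\lip f_n\le G_n$, where $G_n\to g_f$ in $L^p(X)$.
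\end{lemma}

\subsection{Plans}\label{ss:plans}
By a plan we mean a finite nonnegative Borel measure $\pi$ on $X\times X$ with bounded support, whose marginals are absolutely continuous with respect to $\mu$. Its total mass is denoted by $|\pi|$.

Suppose that $c$ is continuous and $V(x)-U(y)\le c(x,y)$ for $\mu\otimes\mu$-almost every $(x,y)\in E_1\times E_2$. Then the inequality holds for all $x\in E_1$ and $y\in E_2$ outside a $\mu$-null set. Indeed, it is a closed condition on $(x,V(x))$ and $(y,U(y))$, so it holds on the product of the supports of $(\mathrm{id},V)_\#(\mu|_{E_1})$ and $(\mathrm{id},U)_\#(\mu|_{E_2})$. In particular, it holds $\pi$-almost everywhere in $E_1\times E_2$ for every plan $\pi$.

\subsection{Curvature}
For a probability measure $\nu=\rho\mu$, let $\Ent(\nu)=\int\rho\log\rho\,d\mu$. Geodesics $\gamma:[0,1]\to X$ have constant speed, and $e_r(\gamma)=\gamma_r$.

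\begin{definition}
Let $K\in\R$. The space satisfies $\CD_q(K,\infty)$ if the following holds for all probability measures $\nu_0,\nu_1$ with bounded densities and bounded supports. There is a probability measure $\Pi$ on geodesics such that $(e_0,e_1)_\#\Pi$ is an optimal coupling of $\nu_0$ and $\nu_1$ for the cost $d^q$, and the measures $\nu_r=(e_r)_\#\Pi$, $0\le r\le1$, satisfy
\begin{equation}\label{CD}
\Ent(\nu_r)\le(1-r)\Ent(\nu_0)+r\Ent(\nu_1)-\frac K2r(1-r)\int d(\gamma_0,\gamma_1)^2\,d\Pi .
\end{equation}
For $1\le N<\infty$, the condition $\CD^e_q(0,N)$ is obtained by replacing \eqref{CD} with
\begin{equation}\label{CDe}
e^{-\Ent(\nu_r)/N}\ge(1-r)e^{-\Ent(\nu_0)/N}+re^{-\Ent(\nu_1)/N}.
\end{equation}
We omit the subscript when $q=2$.
\end{definition}

Every Wasserstein geodesic is induced by such a measure $\Pi$, see \cite{Lis}. Thus all $\CD(K,\infty)$ spaces in the sense of \cite{LV,St} satisfy \eqref{CD} with $q=2$. Condition \eqref{CDe} was introduced in \cite{EKS}. It implies \eqref{CD} with $K=0$, and in essentially non-branching spaces it is equivalent to $\CD(0,N)$. Compact non-branching $\CD(0,N)$ spaces satisfy $\CD_q(0,\infty)$ for every $q$, see \cite{ACCMS}.

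\section{Parabolic minimizers}

\subsection{Euclidean case}
We first explain the idea by a formal computation. Let $v$ and $u$ solve the heat equation in $\R^n$. Suppose that $\rho=(v-\varphi)_+^m$ and $\sigma=(\psi-u)_+^m$ have equal masses, and that $\varphi$ and $-\psi$ are Kantorovich potentials for the quadratic transport from $\rho$ to $\sigma$. Since $D\rho$ is a nonnegative multiple of $Dv-D\varphi$, and similarly for $\sigma$, we have
\[
\int\Big(\rho\,\frac{\partial v}{\partial t}-\sigma\,\frac{\partial u}{\partial t}\Big)dx
=\int(D\sigma\cdot Du-D\rho\cdot Dv)\,dx
\le\int(D\sigma\cdot D\psi-D\rho\cdot D\varphi)\,dx .
\]
The right-hand side is the sum of the inward derivatives of the entropy at the two ends of the Wasserstein geodesic. By convexity it is nonpositive. The left-hand side turns out to be the time derivative of a functional which measures the failure of the inequality $v(x)-u(y)\le|x-y|^2/2$. Only the monotonicity of the operator is used here, and not its linearity.

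\subsection{Metric case}
We need equations with a first order term, since they arise from changes of the dependent variable.

\begin{definition}\label{def:sub}
Let $F:\R\to\R$ and $\beta:[0,T]\to(0,\infty)$ be continuous. Let $V$ be a bounded function on $\Omega_T$ such that $V(\cdot,t)\in N^{1,p}_{\loc}(\Omega)$ for almost every $t$ and
\[
V\in C([0,T];L^2(Y))\cap W^{1,2}_{\loc}(0,T;L^2(Y))\quad\text{for every }Y\Subset\Omega .
\]
We call $V$ an $(F,\beta)$-subsolution if, for almost every $t$,
\begin{equation}\label{sub}
\int\big(\partial_tV-\beta F(V)g_V^p\big)\eta\,d\mu\le\frac\beta p\int\big(g_{V-\eta}^p-g_V^p\big)\,d\mu
\end{equation}
for all bounded nonnegative $\eta\in N^{1,p}(X)$ supported in some $Y\Subset\Omega$. We call $V$ an $(F,\beta)$-supersolution if \eqref{sub} holds for all such nonpositive $\eta$ instead. When $F=0$ and $\beta=1$ we speak of subminimizers and superminimizers. A minimizer is both.
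\end{definition}

The corresponding Euclidean equation is $\partial_tV=\beta(\Delta_pV+F(V)|DV|^p)$. Our sub- and superminimizers satisfy the variational inequality of \cite{KM} with $\alpha=p$. Unlike in \cite{KM}, we ask for a time derivative in $L^2$. Solutions of the Cauchy problem have one, as we now recall.

For $u\in L^2(X)$, let $E(u)=\frac1p\int g_u^p\,d\mu$ if a representative of $u$ has an upper gradient in $L^p(X)$, and let $E(u)=\infty$ otherwise. This functional is convex, lower semicontinuous and densely defined, see \cite{BB,AGS2}. By \cite{Br}, for every $f\in L^2(X)$ there is a unique $u\in C([0,\infty);L^2(X))$, locally Lipschitz for $t>0$, such that $u(0)=f$ and, for almost every $t$,
\begin{equation}\label{flow}
\int\partial_tu\,(u-w)\,d\mu+E(u)\le E(w)\quad\text{for all }w\in L^2(X).
\end{equation}
We write $u(t)=H_tf$. The maps $H_t$ are contractions of $L^2(X)$, and they are homogeneous when $p=2$. If $\mu(X)<\infty$, they commute with the addition of constants, and the choice $w=u\pm1$ shows that they preserve $\int f\,d\mu$.

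Let $\mathcal F$ be the class of bounded functions $f$ such that $f-k\in L^2(X)$ for some constant $k$. For these we set $H_tf=k+H_t(f-k)$. If $\mu(X)<\infty$, then $\mathcal F=L^\infty(X)$.

\begin{lemma}\label{lem:approx}
Let $f-k\in L^2(X)$, and let $I$ be a compact interval containing $k$ and the values of $f$. Then $H_tf$ is a minimizer in $X\times(0,T)$ with values in $I$. Let $B_R$ be the open balls with a fixed center. There are subminimizers $v_R$ in $X\times(0,T)$, with values in $I$, such that
\[
v_R(0)\le f,\qquad v_R\le k\text{ outside }B_R,\qquad \|v_R(t)-H_tf\|_{L^2(X)}\to0
\]
as $R\to\infty$, for every $t$. There are also superminimizers $u_R$ with the same properties and the two inequalities reversed.
\end{lemma}

\begin{proof}
We may assume that $k=0$. Let $E_R(v)=E(v)$ if $v\le0$ almost everywhere outside $B_R$, and $E_R(v)=\infty$ otherwise. The function $f_R=f-f_+1_{X\setminus B_R}$ is in the closure of the domain of $E_R$. Let $v_R$ solve \eqref{flow} for $E_R$ with initial value $f_R$.

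Truncation to $I$ increases neither $E$ nor $E_R$, so both flows take values in $I$ by \cite[Proposition 4.5]{Br}. The choice $w=u-\eta$ in \eqref{flow} gives \eqref{sub}. For $v_R$ this choice is admissible whenever $\eta\ge0$.

Every $u$ with $E(u)<\infty$ is an $L^2$-limit of functions with bounded supports whose energies tend to $E(u)$. To see this, truncate $u$ near zero and at a large height, and then multiply by cutoff functions with small Lipschitz constants. Hence $E_R\to E$ in the sense of Mosco, and the gradient flows converge, see \cite[Theorem 3.66]{At} and \cite[Theorem 3.16]{Br}. The last claim follows by considering $-f$.
\end{proof}

\begin{lemma}\label{lem:change}
Let $p=2$ and let $B$ be smooth with $B'>0$. If $V$ is bounded and $v=B(V)$ is a subminimizer, then $V$ is a $(B''/B',1)$-subsolution. The same holds for superminimizers and supersolutions.
\end{lemma}

\begin{proof}
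Let $\eta\ge0$ be a test function and $W=V-\eta$. We test $v$ with $\tau\eta/B'$, where $B'=B'(V)$ and $\tau>0$ is small. The function $v-\tau\eta/B'=B(V)-\tau(V-W)/B'(V)$ is increasing in both $V$ and $W$, so \eqref{chain} gives
\[
g_{v-\tau\eta/B'}\le B'g_V+\frac\tau{B'}\Big(g_W-g_V+\eta\frac{B''}{B'}g_V\Big).
\]
We have $g_v=B'g_V$ and $\partial_tv=B'\partial_tV$. Dividing \eqref{sub} by $\tau$ and letting $\tau\to0$, we obtain
\[
\int\eta\,\partial_tV\,d\mu\le\int\Big(g_V(g_W-g_V)+\eta\frac{B''}{B'}g_V^2\Big)d\mu .
\]
Finally, $g_V(g_W-g_V)\le\frac12(g_W^2-g_V^2)$. For superminimizers, apply this to $-v$.
\end{proof}

\section{Two-point comparison principle}

In this section we assume one of the following, with $\beta>0$.
\begin{itemize}
\item[(A)] $X$ satisfies $\CD_q(K,\infty)$, $\beta=1$ and $\Gamma=-Kd^2$.
\item[(B)] $X$ satisfies $\CD^e_q(0,N)$ and $\Gamma=N(1-\sqrt\beta)^2$.
\end{itemize}
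For $s>0$ and $d=d(x,y)$ we write
\[
c_s=\frac{d^q}{qs^{q-1}},\qquad \xi=\Big(\frac ds\Big)^{q-1}.
\]
Thus $\xi$ is the derivative of $c_s$ with respect to $d$, and $d=s\xi^{p-1}$.

We begin with two lemmas in which time plays no role. Fix an integer $m\ge3$, a number $S>0$ and functions $V,U$ on $X$ such that
\begin{equation}\label{VU}
|V|,|U|\le S,\qquad V=-S\text{ and }U=S\text{ outside a closed bounded set }Z.
\end{equation}
For a plan $\pi$ with marginals $\rho\mu$ and $\sigma\mu$, where $\rho,\sigma\in L^{1+1/m}(X)$, let
\begin{equation}\label{J}
J(\pi)=\int\big(V(x)-U(y)-c_s\big)\,d\pi-\frac m{m+1}\int\big(\rho^{1+1/m}+\sigma^{1+1/m}\big)\,d\mu .
\end{equation}

Let $\varphi,\psi$ be bounded Lipschitz functions, and set
\[
a=(V-\varphi)_+,\qquad b=(\psi-U)_+ .
\]
We say that $(\varphi,\psi,\pi)$ is \emph{balanced} if the marginals of $\pi$ are $a^m\mu$ and $b^m\mu$, and $\varphi(x)-\psi(y)\le c_s$ everywhere, with equality $\pi$-almost everywhere. For a balanced triple,
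\begin{equation}\label{contact}
V(x)-U(y)-c_s\le a(x)+b(y),\quad\text{with equality $\pi$-almost everywhere.}
\end{equation}
In particular, $0<a(x),b(y)\le2S$ for $\pi$-almost every $(x,y)$, and $\pi$ is concentrated on the set where $V(x)-U(y)>c_s$. This set lies in $Z\times Z$. By \eqref{contact} and Young's inequality, $\pi$ maximizes $J$ and
\begin{equation}\label{value}
J(\pi)=\frac1{m+1}\int(a^{m+1}+b^{m+1})\,d\mu .
\end{equation}
At a pair where $\varphi(x)-\psi(y)=c_s$, the triangle inequality gives $\lip^+\varphi(x)\le\xi$ and $\lip^+(-\psi)(y)\le\xi$. Therefore
\begin{equation}\label{slope}
g_\varphi(x)\le\xi\quad\text{and}\quad g_\psi(y)\le\xi\qquad\text{$\pi$-almost everywhere.}
\end{equation}

\begin{lemma}\label{lem:exist}
If $V,U$ are Lipschitz and satisfy \eqref{VU}, then there is a balanced triple with $|\varphi|,|\psi|\le3S$, whose Lipschitz constants are bounded in terms of $S$, $s$ and $q$ only.
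\end{lemma}

\begin{proof}
Restricting a plan to $Z\times Z$ does not decrease $J$. Along a maximizing sequence of plans on $Z\times Z$, the marginal densities are bounded in $L^{1+1/m}(Z)$. Since $\mu|_Z$ is tight, so is the sequence. By weak upper semicontinuity, $J$ has a maximizer $\pi$.

Let $\varphi_0=V-\rho^{1/m}$ and $\psi_0=U+\sigma^{1/m}$. The variations $(1+\tau h)\pi$, with $h$ bounded, show that $\varphi_0(x)-\psi_0(y)=c_s$ holds $\pi$-almost everywhere. It follows that $\rho^{1/m},\sigma^{1/m}\le2S$. The variations $\pi+\tau\,\mu|_{E_1}\otimes\mu|_{E_2}$, with $\tau>0$ and bounded Borel sets $E_1,E_2$, show that $\varphi_0(x)-\psi_0(y)\le c_s$ holds $\mu\otimes\mu$-almost everywhere. By Section \ref{ss:plans}, there is a null set $\mathcal N$ outside which this inequality holds and $|\psi_0|\le3S$. Define
\[
\varphi(x)=\inf_{y\notin\mathcal N}\big(\psi_0(y)+c_s(x,y)\big),\qquad
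\psi(y)=\sup_{x\in X}\big(\varphi(x)-c_s(x,y)\big).
\]
The complement of $\mathcal N$ is dense, so both functions are bounded by $3S$. Only pairs with $c_s\le7S$ matter in these formulas, which gives the Lipschitz bound.

We have $\varphi(x)-\psi(y)\le c_s$ everywhere, while $\varphi_0\le\varphi$ and $\psi\le\psi_0$ outside $\mathcal N$. Hence all three are equalities $\pi$-almost everywhere. Thus $V-\varphi=\rho^{1/m}$ almost everywhere in $\{\rho>0\}$, and $V=\varphi_0\le\varphi$ almost everywhere in $\{\rho=0\}$. This means that $\rho=a^m$. In the same way $\sigma=b^m$.
\end{proof}

The curvature condition enters only through the next lemma.

\begin{lemma}\label{lem:key}
If $V,U\in N^{1,p}_{\loc}(X)$ satisfy \eqref{VU}, then there is a balanced triple such that
\begin{equation}\label{key}
\frac mp\int\bigg(\frac{\xi^p-g_V(x)^p}{a(x)}+\beta\,\frac{\xi^p-g_U(y)^p}{b(y)}\bigg)d\pi\le\frac1s\int\Gamma\,d\pi .
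\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We first assume that $V,U$ are Lipschitz, and prove \eqref{key} with $\lip V$ and $\lip U$ in place of $g_V$ and $g_U$. Take the triple from Lemma \ref{lem:exist}. We may assume that $\pi\ne0$. Let $\Pi$ be given by the curvature condition for
\[
\nu_0=a^m\mu/|\pi|,\qquad\nu_1=b^m\mu/|\pi| .
\]
The plan $|\pi|(e_0,e_1)_\#\Pi$ has the same marginals as $\pi$ and no larger cost. So it also satisfies $\varphi(x)-\psi(y)=c_s$ almost everywhere, and we may replace $\pi$ by it.

For $\Pi$-almost every $\gamma$, with $d=d(\gamma_0,\gamma_1)$,
\[
\varphi(\gamma_0)-\varphi(\gamma_r)\ge c_s(\gamma_0,\gamma_1)-c_s(\gamma_r,\gamma_1)=rd\,\xi+o(r).
\]
Since $a\ge V-\varphi$, with equality at $\gamma_0$, we get
\begin{equation}\label{da}
\liminf_{r\to0}\frac{a(\gamma_r)-a(\gamma_0)}r\ge s\xi^{p-1}\big(\xi-\lip V(\gamma_0)\big)\ge\frac sp\big(\xi^p-\lip V(\gamma_0)^p\big).
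\end{equation}

Almost all the geodesics lie in one bounded set $Z'$. For a bounded function $h$ on $Z'$ with positive infimum, Jensen's inequality gives
\[
\Ent(\nu_r)\ge\int\log h\,d\nu_r-\log\int_{Z'}h\,d\mu .
\]
We choose $h=(a^m+r^2)/|\pi|$ and obtain
\[
\frac{\Ent(\nu_r)-\Ent(\nu_0)}r\ge\int\frac1r\log\frac{a(\gamma_r)^m+r^2}{a(\gamma_0)^m}\,d\Pi-\frac{r\mu(Z')}{|\pi|}.
\]
There is a constant $C$ such that $|a(\gamma_r)-a(\gamma_0)|\le Cr$ for almost every $\gamma$. If $a(\gamma_0)\ge2Cr$, the integrand is at least $-2mC/a(\gamma_0)$. Otherwise it is nonnegative for small $r$, because $(2Cr)^m\le r^2$. The function $1/a(\gamma_0)$ is $\Pi$-integrable, since $\int a^{m-1}\,d\mu<\infty$. Fatou's lemma and \eqref{da} now give
\[
\delta_0:=\liminf_{r\to0}\frac{\Ent(\nu_r)-\Ent(\nu_0)}r\ge\frac{sm}{p|\pi|}\int\frac{\xi^p-\lip V(x)^p}{a(x)}\,d\pi .
\]
The same argument for $-U$, $-\psi$ and the reversed geodesics gives
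\[
\delta_1:=\liminf_{r\to0}\frac{\Ent(\nu_{1-r})-\Ent(\nu_1)}r\ge\frac{sm}{p|\pi|}\int\frac{\xi^p-\lip U(y)^p}{b(y)}\,d\pi .
\]

Let $\omega=\Ent(\nu_1)-\Ent(\nu_0)$. In case (A), \eqref{CD} bounds $\delta_0$ and $\delta_1$ from above by $\pm\omega-\frac K2\int d^2\,d\Pi$, respectively. In case (B), \eqref{CDe} gives
\[
\delta_0+\beta\delta_1\le N(1-e^{-\omega/N})+\beta N(1-e^{\omega/N})\le N(1-\sqrt\beta)^2 .
\]
In both cases $\delta_0+\beta\delta_1\le|\pi|^{-1}\int\Gamma\,d\pi$, which proves the claim.

\emph{Step 2.} In the general case, apply Lemma \ref{lem:density} to $V+S$ and $S-U$. This gives Lipschitz functions $V_n,U_n$ which satisfy \eqref{VU} with one enlarged set $Z$. Let $(\varphi_n,\psi_n,\pi_n)$ be the triples from Step 1.

Along a subsequence, $\varphi_n\to\varphi$ and $\psi_n\to\psi$ pointwise, by the uniform Lipschitz bound and separability. Then $a_n\to a$ and $b_n\to b$ boundedly almost everywhere, and these functions vanish almost everywhere outside $Z$. The plans $\pi_n$ are tight, so a further subsequence converges weakly to a plan $\pi$ with marginals $a^m\mu$ and $b^m\mu$. Passing to the limit in
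\[
\int c_s\,d\pi_n=\int(\varphi_na_n^m-\psi_nb_n^m)\,d\mu,
\]
we see that $(\varphi,\psi,\pi)$ is balanced.

It remains to pass to the limit in the inequality. The right-hand side of \eqref{key} converges. By Lemma \ref{lem:density},
\[
\limsup_{n\to\infty}\int a_n^{m-1}(\lip V_n)^p\,d\mu\le\int a^{m-1}g_V^p\,d\mu=\int\frac{g_V(x)^p}{a(x)}\,d\pi .
\]
Let $\varepsilon>0$. The functions $1/(a_n+\varepsilon)$ converge to $1/(a+\varepsilon)$ in $L^1(Z)$, and the limit can be approximated in $L^1(Z)$ by bounded continuous functions. Since the marginal densities are uniformly bounded, it follows that
\[
\liminf_{n\to\infty}\int\frac{\xi^p}{a_n(x)}\,d\pi_n\ge\lim_{n\to\infty}\int\frac{\xi^p}{a_n(x)+\varepsilon}\,d\pi_n=\int\frac{\xi^p}{a(x)+\varepsilon}\,d\pi .
\]
We let $\varepsilon\to0$, and treat the terms with $U$ in the same way.
\end{proof}

We now let $s$ depend on time. In case (B), $\beta$ may depend on time as well.

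\begin{theorem}\label{thm:main}
Assume \textup{(A)} or \textup{(B)}. Let $V$ be an $(F,1)$-subsolution and $U$ a $(G,\beta)$-supersolution in $\Omega_T$. Let $s,\kappa\in C^1([0,T])$ with $s>0$, and set
\[
c(t,d)=\frac{d^q}{q\,s(t)^{q-1}}+\kappa(t).
\]
Suppose that for all $t\in[0,T]$, $d\ge0$ and $z_1,z_2\in\R$ with $z_1-z_2>c(t,d)$,
\begin{equation}\label{structure}
\big(F(z_1)-\beta G(z_2)\big)\xi^p+\frac\Gamma s\le-\frac{s'}p\,\xi^p+\kappa' .
\end{equation}
Suppose also that
\begin{equation}\label{twopoint}
V(x,t)-U(y,t)\le c(t,d(x,y))
\end{equation}
holds almost everywhere in $\Omega\times\Omega$ for $t=0$, and almost everywhere in $(\Omega\times\Omega)\setminus(Y\times Y)$ for almost every $t$, where $Y\Subset\Omega$ is fixed. Then \eqref{twopoint} holds almost everywhere in $\Omega\times\Omega$ for every $t\in[0,T]$.
\end{theorem}

\begin{proof}
Note that the right-hand side of \eqref{structure} equals $\partial_tc$. Fix $m\ge3$ and choose $S$ with $|V|,|U+\kappa|\le S$. Let $J_t$ be the functional \eqref{J} for $V(\cdot,t)$, $U(\cdot,t)+\kappa(t)$ and $s(t)$, and let
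\[
M(t)=\sup\{J_t(\pi):\pi\text{ is a plan on }Y\times Y\}\ge0 .
\]
Plans with $J_t\ge0$ have marginal densities bounded in $L^{1+1/m}(Y)$, uniformly in $t$. Since $V$ and $U$ are continuous in time with values in $L^{m+1}(Y)$, the function $M$ is continuous. The initial condition and Section \ref{ss:plans} give $M(0)=0$.

\emph{Step 1: the maximizing plan.} Let $0\le\chi\le1$ be a Lipschitz function which equals $1$ on $Y$ and is supported in some $Y'\Subset\Omega$. For almost every $t$, Lemma \ref{lem:key} applies to
\[
\widetilde V=\chi V-(1-\chi)S,\qquad\widetilde U=\chi(U+\kappa)+(1-\chi)S .
\]
Let $(\varphi,\psi,\pi)$ be the resulting triple. In $\Omega$ we have $\widetilde V\le V$ and $\widetilde U\ge U+\kappa$. By \eqref{contact}, the lateral condition and Section \ref{ss:plans}, the plan $\pi$ is concentrated on $Y\times Y$, and $V(x,t)-U(y,t)>c$ holds $\pi$-almost everywhere. In particular, $a$ and $b$ vanish almost everywhere outside $Y$, and $M(t)=J_t(\pi)$. On $Y$ the modified functions agree with $V$ and $U+\kappa$, and so do their upper gradients.

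The marginal densities of $\pi$ are at most $(2S)^m$. Using the maximizers at times $t$ and $t'$, we find that $|M(t)-M(t')|$ is at most a constant times
\[
\|V(t)-V(t')\|_{L^1(Y)}+\|U(t)-U(t')\|_{L^1(Y)}+|t-t'| .
\]
Thus $M$ is locally absolutely continuous in $(0,T)$. The function $t'\mapsto M(t')-J_{t'}(\pi)$ has a minimum at $t$. Hence, for almost every $t$,
\begin{equation}\label{Mprime}
M'(t)=\int a^m\partial_tV\,d\mu-\int b^m\partial_tU\,d\mu-\int\partial_tc\,d\pi .
\end{equation}

\emph{Step 2: the test functions.} We use $\eta=\tau a^m$ in \eqref{sub}. For small $\tau>0$, \eqref{chain} and locality give
\[
g_{V-\tau a^m}\le(1-\tau ma^{m-1})g_V+\tau ma^{m-1}g_\varphi .
\]
We divide by $\tau$, let $\tau\to0$ and use \eqref{slope}. Writing $g=g_V(x)$, we obtain
\[
\int a^m\partial_tV\,d\mu\le\int\Big(F(V(x))\,g^p+\frac m{a(x)}\,g^{p-1}(\xi-g)\Big)d\pi .
\]
Let
\[
D(\xi,g)=\frac{\xi^p-g^p}p-g^{p-1}(\xi-g).
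\]
By strict convexity, $D\ge0$ with equality only when $g=\xi$. Moreover, $D(\xi,g)/g^p\to1/q$ as $g\to\infty$, uniformly for bounded $\xi$. Choose $C_0$, independent of $m$ and $t$, such that $|F(V)|,|G(U)|\le C_0$ and $\xi\le C_0$ on $Y\times Y$. Then
\[
\varepsilon_m:=\sup_{0\le\xi\le C_0,\ g\ge0}\Big(C_0|g^p-\xi^p|-\frac m{2S}D(\xi,g)\Big)\to0\quad\text{as }m\to\infty .
\]
Since $a(x)\le2S$, we conclude that
\[
\int a^m\partial_tV\,d\mu\le\int\Big(F(V(x))\,\xi^p+\frac mp\,\frac{\xi^p-g_V(x)^p}{a(x)}+\varepsilon_m\Big)d\pi .
\]
Testing $U$ with $-\tau b^m$, we get in the same way
\[
-\int b^m\partial_tU\,d\mu\le\beta\int\Big(-G(U(y))\,\xi^p+\frac mp\,\frac{\xi^p-g_U(y)^p}{b(y)}+\varepsilon_m\Big)d\pi .
\]

\emph{Step 3: conclusion.} We insert these estimates into \eqref{Mprime}, and apply \eqref{key} and then \eqref{structure}. With $C=1+\max\beta$, the result is
\[
M'(t)\le C\varepsilon_m|\pi|\le C\varepsilon_m\,\mu(Y)^{\frac1{m+1}}\big((m+1)M(t)\big)^{\frac m{m+1}},
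\]
where the second step follows from H\"older's inequality and \eqref{value}. Since $M(0)=0$, integration gives
\[
\big((m+1)M(t)\big)^{\frac1{m+1}}\le CT\varepsilon_m\,\mu(Y)^{\frac1{m+1}} .
\]
By \eqref{value}, the left-hand side bounds the $L^{m+1}$-norms of $a$ and $b$. Thus \eqref{contact} implies
\[
\big\|\big(V(x,t)-U(y,t)-c\big)_+\big\|_{L^{m+1}(Y\times Y)}\le2CT\varepsilon_m\,\mu(Y)^{\frac2{m+1}}
\]
for almost every $t$. Letting $m\to\infty$ proves \eqref{twopoint} for almost every $t$. The remaining times follow by continuity in $L^2$.
\end{proof}

\section{Lipschitz regularity and Harnack inequalities}

For the Cauchy problem, the lateral condition reduces to a condition on two constants.

\begin{lemma}\label{lem:global}
Assume \textup{(A)} or \textup{(B)}. For $i=1,2$, let $f_i-k_i\in L^2(X)$, and let $A_i$ be smooth with $A_i'>0$ near a compact interval containing $k_i$ and the values of $f_i$. If $p\ne2$, let $A_i$ be the identity. Set
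\[
\theta(t)=\int_0^t\beta\,dt',\qquad F=\frac{(A_1^{-1})''}{(A_1^{-1})'},\qquad G=\frac{(A_2^{-1})''}{(A_2^{-1})'} .
\]
Suppose that \eqref{structure} holds and that $A_1(k_1)-A_2(k_2)\le\kappa$ on $[0,T]$. If
\[
A_1(H_tf_1(x))-A_2(H_{\theta(t)}f_2(y))\le c(t,d(x,y))
\]
holds almost everywhere for $t=0$, then it does so for every $t\in[0,T]$.
\end{lemma}

\begin{proof}
Let $v_R$ and $u_R$ be given by Lemma \ref{lem:approx} for $f_1$ and $f_2$, respectively. By Lemma \ref{lem:change}, $V=A_1(v_R(t))$ is an $(F,1)$-subsolution and $U=A_2(u_R(\theta(t)))$ is a $(G,\beta)$-supersolution. They satisfy \eqref{twopoint} for $t=0$. They also satisfy it when both $x$ and $y$ are outside $B_R$ and, being bounded, when $d(x,y)$ is at least some $R_0$. We apply Theorem \ref{thm:main} with $\Omega=X$ and with $Y$ the closed ball of radius $R+R_0$. Then we let $R\to\infty$.
\end{proof}

By Section \ref{ss:plans}, a function with $u(x)-u(y)\le\Lambda d(x,y)$ almost everywhere has a $\Lambda$-Lipschitz representative. We always use this representative. We also use the identity
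\begin{equation}\label{young}
\Lambda d=\inf_{s>0}\Big(\frac{d^q}{qs^{q-1}}+\frac{s\Lambda^p}p\Big),
\end{equation}
in which $s$ may be restricted to rational values.

\begin{theorem}\label{thm:p}
Let $X$ satisfy $\CD_q(K,\infty)$, where either $p=2$ or $K=0$. Let $f_1,f_2\in L^2(X)\cap L^\infty(X)$, $s>0$ and $\kappa\ge0$. If $f_1(x)-f_2(y)\le c_s+\kappa$ almost everywhere, then for every $t>0$
\[
H_tf_1(x)-H_tf_2(y)\le e^{-2Kt}c_s+\kappa\quad\text{almost everywhere.}
\]
In particular, $\Lip(H_tf)\le e^{-Kt}\Lip(f)$ for every Lipschitz function $f\in\mathcal F$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:global} with $A_i$ the identity, $k_i=0$ and $s(t)=se^{2Kt}$. For $p=2$ we have $\Gamma/s(t)=-Ks(t)\xi^2$, so \eqref{structure} is an equality. For $K=0$ both of its sides vanish. The last claim follows by subtracting a constant from $f$ and using \eqref{young}.
\end{proof}

From now on $p=2$. Let $\Phi$ be the distribution function of the standard Gaussian measure on $\R$, and let
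\[
L(t)=\Big(\frac K{e^{2Kt}-1}\Big)^{1/2},
\]
which is read as $(2t)^{-1/2}$ when $K=0$. Given $\ell_0>0$, define $\ell(t)>0$ by
\[
\ell(t)^{-2}=\ell_0^{-2}e^{2Kt}+L(t)^{-2}.
\]
Then $\ell\le L$, $\ell(0)=\ell_0$ and $\ell'=-\ell^3-K\ell$.

\begin{lemma}\label{lem:gauss}
Let $X$ satisfy $\CD(K,\infty)$. Let $w\in\mathcal F$ be $\ell_0$-Lipschitz and let $r_0\ge0$. Set $f_1=\Phi(w)$ and $f_2=\Phi(w+\ell_0r_0)$. Then for all $t>0$ and $x,y\in X$,
\[
\Phi^{-1}(H_tf_1(x))-\Phi^{-1}(H_tf_2(y))\le\ell(t)\big(d(x,y)-r_0e^{Kt}\big).
\]
\end{lemma}

\begin{proof}
The functions $H_tf_i$ are Lipschitz by Theorem \ref{thm:p}. Let $r(t)=r_0e^{Kt}$ and note that $(\ell r)'=-\ell^3r$. Fix $T>0$ and $d_1>0$, and let $h$ solve
\[
h'=Kh+2\ell^2(h-r),\qquad h(T)=d_1 .
\]
Then $h>0$ on $[0,T]$. This is clear if $r_0=0$. Otherwise $h/r-1$ has constant sign and nondecreasing absolute value, and it exceeds $-1$ at $T$.

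We choose $s=h/\ell$ and $\kappa=\ell(h/2-r)$. Then
\[
c(t,d)=\frac{d^2}{2s}+\kappa=\ell(d-r)+\frac{\ell(d-h)^2}{2h},
\]
and differentiation gives $s'=2Ks+3\ell h-2\ell r$ and $\kappa'=s\ell^4/2$. Since $c=s\xi^2/2+\kappa$, it follows that
\[
c\,\xi^2+Ks\xi^2-\frac{s'}2\xi^2+\kappa'=\frac s2(\xi^2-\ell^2)^2\ge0 .
\]
For $A_1=A_2=\Phi^{-1}$ we have $F(z)=G(z)=-z$, so this inequality implies \eqref{structure}.

Choose $k$ with $w-k\in L^2(X)$, and let $k_1=\Phi(k)$ and $k_2=\Phi(k+\ell_0r_0)$. Then $A_1(k_1)-A_2(k_2)=-\ell_0r_0\le-\ell r\le\kappa$. The initial inequality holds because $w$ is $\ell_0$-Lipschitz. By Lemma \ref{lem:global}, at time $T$ the left-hand side of the claim is at most $c(T,d(x,y))$. We finish by letting $d_1\to d(x,y)$.
\end{proof}

\begin{theorem}\label{thm:lip}
Let $X$ satisfy $\CD(K,\infty)$, and let $f\in\mathcal F$ and $t>0$. Then $H_tf$ is Lipschitz continuous and
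\begin{equation}\label{reg}
\Lip(H_tf)\le\frac{L(t)}{\sqrt{2\pi}}\,(\sup f-\inf f).
\end{equation}
If $0\le f\le1$, then for all $x,y\in X$,
\begin{equation}\label{revisop}
H_tf(x)\le\Phi\big(\Phi^{-1}(H_tf(y))+L(t)\,d(x,y)\big).
\end{equation}
If $f\ge0$ and $\lambda>1$, then for all $x,y\in X$,
\begin{equation}\label{wang}
(H_tf(x))^\lambda\le H_t(f^\lambda)(y)\,\exp\Big(\frac{\lambda L(t)^2d(x,y)^2}{2(\lambda-1)}\Big).
\end{equation}
\end{theorem}

\begin{proof}
If $f$ is Lipschitz and $\delta\le f\le1-\delta$ for some $\delta>0$, then \eqref{revisop} follows from Lemma \ref{lem:gauss} with $w=\Phi^{-1}(f)$ and $r_0=0$. For general $0\le f\le1$, we approximate $f$ in $L^2$ by Lipschitz functions with values in $[0,1]$, and use
\[
H_t(\delta+(1-2\delta)f)=\delta+(1-2\delta)H_tf .
\]
This gives \eqref{revisop} almost everywhere. Since $\Phi'\le(2\pi)^{-1/2}$, we obtain \eqref{reg} after an affine change of $f$. Then \eqref{revisop} holds everywhere by continuity.

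For \eqref{wang}, the same approximation allows us to assume that $f$ is Lipschitz with a positive infimum. Choose $k>0$ with $f-k\in L^2(X)$. We take $f_1=f$, $f_2=f^\lambda$, $k_1=k$ and $k_2=k^\lambda$, together with $A_1=\lambda\log$ and $A_2=\log$. Then $F=1/\lambda$ and $G=1$. For $s_0>0$, let
\[
s(t)=s_0e^{2Kt}+\Big(1-\frac1\lambda\Big)L(t)^{-2},\qquad\kappa=\frac{s_0}2\Lip(\lambda\log f)^2 .
\]
We have $s'=2Ks+2(1-1/\lambda)$, so \eqref{structure} is an equality. The initial inequality follows from \eqref{young}. We apply Lemma \ref{lem:global} and let $s_0\to0$.
\end{proof}

Letting $t\to\infty$ in Lemma \ref{lem:gauss} gives a purely geometric result.

\begin{theorem}\label{thm:iso}
Let $X$ satisfy $\CD(K,\infty)$ with $K>0$ and $\mu(X)=1$. Then for every Borel set $A$ with $0<\mu(A)<1$ and every $r>0$,
\[
\mu(\{x:d(x,A)<r\})\ge\Phi\big(\Phi^{-1}(\mu(A))+\sqrt K\,r\big).
\]
\end{theorem}

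\begin{proof}
Let $r_0,\varepsilon>0$ with $r_0+\varepsilon<r$. We apply Lemma \ref{lem:gauss} to
\[
w=\ell_0\big(\varepsilon-\min\{d(\cdot,A),r\}\big).
\]
As $t\to\infty$, the Lipschitz constants of $H_tf_i$ tend to zero by Theorem \ref{thm:p}. These functions are uniformly bounded and their integrals are preserved, so $H_tf_i\to\int f_i\,d\mu$ pointwise. Moreover, $\ell(t)\to0$ and $\ell(t)e^{Kt}\to(\ell_0^{-2}+K^{-1})^{-1/2}$. Hence
\[
\Phi^{-1}\Big(\int f_2\,d\mu\Big)\ge\Phi^{-1}\Big(\int f_1\,d\mu\Big)+r_0(\ell_0^{-2}+K^{-1})^{-1/2}.
\]
As $\ell_0\to\infty$, we have $f_1\to1$ on $A$, and $f_2\to0$ where $d(\cdot,A)\ge r$. This proves the claim with $r_0$ in place of $r$ on the right-hand side. Finally, we let $r_0\to r$.
\end{proof}

A dimension bound allows us to compare two different times.

\begin{theorem}\label{thm:LY}
Let $X$ satisfy $\CD^e(0,N)$, and let $f\in\mathcal F$ be nonnegative. Then for all $x,y\in X$ and $0<t_1<t_2$,
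\[
H_{t_1}f(x)\le H_{t_2}f(y)\,\Big(\frac{t_2}{t_1}\Big)^{N/2}\exp\Big(\frac{d(x,y)^2}{4(t_2-t_1)}\Big).
\]
\end{theorem}

\begin{proof}
Both $H_{t_1}f$ and $H_{t_2}f$ are continuous by Theorem \ref{thm:lip}. As before, we may assume that $f$ is Lipschitz with a positive infimum. Let $T=t_1$ and $\varepsilon=1/t_1-1/t_2$, and set
\[
\theta(t)=\frac t{1-\varepsilon t},\qquad\beta(t)=\theta'(t)=\frac1{(1-\varepsilon t)^2},
\]
so that $\theta(t_1)=t_2$. We take $f_1=f_2=f$, $k_1=k_2>0$ and $A_1=A_2=\log$, so $F=G=1$. For $s_0>0$, let
\[
s(t)=s_0+2(\theta(t)-t),\qquad\kappa(t)=\frac{s_0}2\Lip(\log f)^2-\frac N2\log(1-\varepsilon t).
\]
Then $s'/2=\beta-1$ and, for $t>0$,
\[
\kappa'=\frac{N\varepsilon}{2(1-\varepsilon t)}=\frac{N(\sqrt\beta-1)^2}{2(\theta-t)}\ge\frac\Gamma s .
\]
Thus \eqref{structure} holds in case (B), and the initial inequality follows from \eqref{young}. We apply Lemma \ref{lem:global}, let $s_0\to0$ and note that $1-\varepsilon t_1=t_1/t_2$.
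\end{proof}

The constants in these theorems are sharp. For $K>0$, consider the real line with the Gaussian measure of variance $1/K$. If $f$ is the characteristic function of $(-\infty,0)$, then $H_tf(x)=\Phi(-L(t)x)$. This gives equality in \eqref{reg}, and in \eqref{revisop} for $x\le y$. Half-lines give equality in Theorem \ref{thm:iso}. The heat kernel of $\R^N$ shows that Theorem \ref{thm:LY} is sharp.

We close by showing that the Lipschitz estimate does not extend to parabolic quasiminimizers, however close to one their constant is.

\begin{example}
Let $X$ be the closed unit disc in $\R^2$ with the Lebesgue measure, which is a $\CD(0,2)$ space. Let $0<\vartheta<1$, and let $k$ be a positive zero of the derivative of the Bessel function $J_\vartheta$. In polar coordinates, set
\[
u(r,\omega,t)=e^{-k^2t}J_\vartheta(kr)\cos\omega .
\]
This bounded function is a weak solution of $\partial_tu=\dvg(A\,Du)$ with zero conormal derivative, where $A$ has the eigenvalue $1$ in the radial direction and $\vartheta^2$ in the angular direction. Let $\phi$ be a Lipschitz function with compact support in $X\times(0,\infty)$, and write $dz=dx\,dt$. From
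\[
2A\,Du\cdot D\phi\le A(Du+D\phi)\cdot(Du+D\phi)-A\,Du\cdot Du
\]
we obtain
\[
\frac2{\vartheta^2}\int u\,\frac{\partial\phi}{\partial t}\,dz+\int_{\{\phi\ne0\}}|Du|^2\,dz\le\frac1{\vartheta^2}\int_{\{\phi\ne0\}}|Du+D\phi|^2\,dz .
\]
Thus $u$ is a parabolic quasiminimizer in the sense of \cite{KM}, with constant $\vartheta^{-2}$. Near the origin it behaves like a multiple of $r^\vartheta\cos\omega$, so it is not Lipschitz continuous at any time.
\end{example}

\end{document}
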